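# Topological invariance of helicity for generic flows, and of contact volume in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1973 Arnold asked whether the helicity of an exact volume-preserving vector field is invariant under volume-preserving homeomorphisms. Edtmair and Seyfaddini proved this for fields without zeros. We prove it for all fields with nondegenerate zeros, which form an open and dense set, and for several classes of fields with arbitrary zero sets. We also prove that topologically conjugate Reeb flows on closed 3-manifolds have the same contact volume, with no assumption on the conjugacy. In particular, closed surfaces with $C^0$-conjugate geodesic flows have the same area.

## 1. Introduction

Throughout, $M$ and $M'$ are closed, connected, oriented smooth 3-manifolds. Volume forms are smooth and positive, and are identified with measures.

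### 1.1. Two problems

A smooth vector field $X$ on $(M,\mu)$ is *exact* if $\iota_X\mu=d\alpha$ for some 1-form $\alpha$. Its *helicity* is
$$\mathcal H(X)=\int_M\alpha\wedge d\alpha=\int_M\alpha(X)\,d\mu .$$

**Arnold's problem** ([Ar]; [AK, III, Problem 4.8]; [Gh, §1.4]). Suppose the flows of two exact fields are conjugate by a homeomorphism preserving volume and orientation. Are their helicities equal?

Gambaudo and Ghys [GG] proved this for certain suspensions. Müller and Spaeth [MS1] treated certain conjugacies between flows preserving a regular contact form. The best previous result is that of Edtmair and Seyfaddini [ES]: the answer is yes for smooth *nowhere vanishing* fields. Their proof uses the recent extension of the Calabi homomorphism to Hamiltonian homeomorphisms. They state that the problem remains open for flows with fixed points, and announce future work on nondegenerate zeros. I know of no proof of that case in the literature. Since nondegenerate zeros persist under perturbation, nowhere vanishing fields are not dense.

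**The volume problem.** Do topologically conjugate Reeb flows have the same contact volume?

Croke and Kleiner [CK] proved this for $C^1$ conjugacies, and deduced that $C^1$-conjugate geodesic flows have equal volume. For three-dimensional contact Anosov flows, every conjugacy is smooth [FO]. For negatively curved surfaces, Croke and Dairbekov [CD] showed that an inequality of marked length spectra implies the same inequality of areas. To my knowledge the general $C^0$ case was open even for geodesic flows of surfaces. The theorem of [ES] does not apply, because it assumes that the conjugacy preserves volume.

### 1.2. Results

In this paper a *flow* is a continuous flow $\varphi$ whose orbits are $C^1$ and whose velocity field $X$ is continuous. We write $x_s=\varphi^s(x)$, and $\kappa(x)$ for the closure of the orbit of $x$.

A flow on $(M,\mu)$ is *exact* if it preserves $\mu$ and $X$ is a uniform limit of smooth exact fields. Helicity extends continuously to such limits, by formula (2) below.

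Call a point *loop-free* if it has a neighbourhood $U$ with the following property. For each $\varepsilon>0$ there is $\delta>0$ such that every orbit arc in $U$ whose endpoints are within $\delta$ of each other has diameter less than $\varepsilon$. Points with $X\ne0$ and nondegenerate zeros are loop-free (Lemma 6).

**Theorem A.** *Let $X$ and $Y$ be the velocity fields of exact flows on $(M,\mu)$ and $(M',\mu')$ that are conjugate by a homeomorphism preserving volume and orientation. Suppose that almost every $x\in M$ satisfies at least one of the following.*

- *(a) The set $\{y:\kappa(y)=\kappa(x)\}$ has zero volume.*
- *(b) Every zero of $X$ in $\kappa(x)$ is loop-free.*
- *(c) $X$ is smooth and $x$ has a nonzero Lyapunov exponent.*

*Then $\mathcal H(X)=\mathcal H(Y)$.*

**Corollary.** *Arnold's problem has a positive answer, with no further assumption on $Y$, in each of these cases.*

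1. *$X$ is smooth and its zeros are nondegenerate. More generally, it suffices that at each zero $DX$ has an eigenvalue off the imaginary axis.*
2. *$X=\rho W$, where $\rho\ge0$ and $W$ is continuous and nowhere zero.*
3. *The flow has a continuous first integral whose level sets have zero volume.*
4. *$X$ is smooth and has a nonzero Lyapunov exponent almost everywhere.*

Exact fields span every tangent space, so by transversality case 1 covers an open and dense set of smooth exact fields. Cases 2–4 place no nondegeneracy condition on the zeros. Case 2 contains the invariance theorem of [ES] and extends it to continuous fields.

**Theorem B.** *Let $\alpha,\alpha'$ be contact forms on $M,M'$, with Reeb fields $R,R'$ and volume measures $\mu=|\alpha\wedge d\alpha|$ and $\mu'=|\alpha'\wedge d\alpha'|$. Let $r:M'\to(0,\infty)$ be continuous. Suppose a homeomorphism $f$ conjugates the flow of $R$ to the time change of the flow of $R'$ with velocity $rR'$. Then $f$ preserves the contact orientations, and*
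$$\int_M r\circ f\,d\mu=\int_{M'}\frac{d\mu'}{r}.$$
*In particular, topologically conjugate Reeb flows ($r=1$) have the same contact volume. If $r\ge1$, then $\mu(M)\le\mu'(M')$, with equality only if $r\equiv1$.*

The contact volume of the unit cotangent bundle of a Riemannian surface is $2\pi$ times its area. So **closed Riemannian surfaces with $C^0$-conjugate geodesic flows have the same area.**

Theorem B settles the volume problem in dimension three. Theorem A settles Arnold's problem for generic fields, but not for all fields. By Theorem A and Lemma 6, a smooth counterexample would need a positive-volume set of points with zero Lyapunov exponents and a common orbit closure. That closure would have to contain a zero that has purely imaginary spectrum and is not isolated as an invariant set. I do not exclude this case.

### 1.3. Method

Müller and Spaeth [MS2] prove that a topological contact isotopy determines its Hamiltonian, which in the smooth case is $\alpha(X)$. They deduce a transformation law under topological conjugacy. Following Buhovsky and Seyfaddini [BS], they subtract two generators of the same topological dynamics to obtain a *null Hamiltonian*. They then show that it vanishes using linearity, translations, convolution and closedness.

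Our argument, for an arbitrary conjugacy, loosely resembles theirs, with $\alpha$ a primitive of $\iota_X\mu$.

- The null object is the difference $N(x,y)$ of the two Gauss linking kernels.
- The translations are $(x,y)\mapsto(x_s,y_t)$.
- Convolving $N$ with volume gives a continuous null Hamiltonian $n$, whose mean is $\mathcal H(Y)-\mathcal H(X)$.
- The invariant measures annihilating $n$ form a closed convex set, which we show contains $\mu$.

The main step is an ergodic argument. It combines the mass transport principle [BLPS] with the classical fact that an integrable measurable coboundary has mean zero. That fact also underlies [GG]. No symplectic rigidity theorem is used.

## 2. The Gauss kernel

Fix a Riemannian distance $d$ on $M$. Let $\Delta\subset M\times M$ be the diagonal, let $\mathcal C=(M\times M)\setminus\Delta$, and let $p_1,p_2$ be the projections. The following construction is standard; compare [BC, Vo].

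**Lemma 1.** *There is a smooth 2-form $\Omega$ on $\mathcal C$ with these properties.*

1. *$|\Omega_{(x,y)}|\le \mathrm{const}\cdot d(x,y)^{-2}$.*
2. *$d\Omega=\Theta$, where $\Theta$ is a finite sum of 3-forms $p_1^*a\wedge p_2^*b$ with $a,b$ smooth closed forms on $M$.*
3. *Exchanging the factors sends $\Omega$ to $-\Omega$.*
4. *For every volume form $\mu$ and every smooth exact field $X$ on $(M,\mu)$, the 1-form*
$$A_x(v)=\int_M\Omega_{(x,y)}\big((v,0),(0,X(y))\big)\,d\mu(y)$$
*is smooth and satisfies $dA=\iota_X\mu$.*

*Proof.* Compactify $\mathcal C$ by replacing $\Delta$ with its normal sphere bundle. The result $\widehat{\mathcal C}$ is a compact manifold with boundary, and $p_1:\widehat{\mathcal C}\to M$ is a fibre bundle. Since $TM$ is trivial, a collar of the boundary has the form $M\times S^2\times[0,1)$.

Let $\omega_0$ be the pullback to the collar of an area form on $S^2$ of total area one. Let $\chi$ be a cutoff supported in the collar and equal to one near the boundary. Then $d(\chi\omega_0)$ vanishes near the boundary, so it is a smooth closed form on $M\times M$. By the Künneth theorem it equals $\Theta_0+d\xi$, with $\Theta_0$ as in property 2 and $\xi$ smooth on $M\times M$.

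Let $\Omega$ be the antisymmetric part of $\chi\omega_0-\xi$ under exchange of the factors. It is smooth on $\widehat{\mathcal C}$, which gives property 1. Properties 2 and 3 hold by construction. The exchange acts antipodally on each boundary sphere, so $\Omega$ still has integral one on each of them.

Put $\omega=\iota_X\mu$. Up to sign, $A$ is the integral of $\Omega\wedge p_2^*\omega$ along the fibres of $p_1$, so it is smooth. By Stokes' formula for fibre integrals, $dA$ is the sum of two terms. The interior term is, up to sign, the fibre integral of $\Theta\wedge p_2^*\omega$. It vanishes because $\omega$ is exact and each $b$ is closed. The boundary term is $\pm\omega$, because $p_1=p_2$ on the boundary. The sign does not depend on $X$ or $\mu$, so we replace $\Omega$ by $-\Omega$ if necessary. ∎

For a continuous field $X$, define
$$G_X(x,y)=\Omega\big((X(x),0),(0,X(y))\big).$$
This kernel is symmetric by property 3. By property 1, it is integrable against any product of two finite measures one of which has bounded density. For the same reason, $x\mapsto\int G_X(x,y)\,d\mu(y)$ is continuous. For smooth exact $X$ we have
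$$\int G_X(x,y)\,d\mu(y)=A(X)(x),\tag{1}$$
and hence
$$\mathcal H(X)=\iint G_X\,d\mu\,d\mu.\tag{2}$$
The right side of (2) is continuous under uniform convergence of $X$. It therefore gives the continuous extension of helicity used in §1.2.

## 3. The null kernel is a divergence

Let $f:M\to M'$ be an orientation-preserving conjugacy between flows with velocity fields $X$ and $Y$. We use two classical theorems.

- Every homeomorphism between closed smooth 3-manifolds is a uniform limit of diffeomorphisms (Moise, Munkres; see [Mu]).
- The homeomorphism group of a compact manifold is locally contractible (Černavskii, Edwards–Kirby [EK]).

Choose a diffeomorphism $\Psi$ sufficiently close to $f$, and pull back all data on $M'$ by $\Psi$. This changes neither helicity nor contact volume. We may thus assume that both flows are on $M$ and are conjugated by $k=\Psi^{-1}f$. We may also assume there is an isotopy of homeomorphisms $k_q$, $q\in I=[0,1]$, from the identity to $k$, moving every point by less than $\delta_0$. Here $10\delta_0$ is less than the injectivity radius.

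Write $K=k\times k$ and $\Phi^{s,t}(x,y)=(x_s,y_t)$. Let $q\mapsto c_q(x)$ be the minimal geodesic from $x$ to $k(x)$, and put $\Gamma_q=c_q\times c_q$.

Although $k$ is only continuous, $s\mapsto k(x_s)$ is $C^1$, with velocity $Y(k(x_s))$. So $K$ and $\Gamma$ can be differentiated along $\Phi$. Denote these derivatives by $\partial_s$ and $\partial_t$. Define
$$\theta=\int_0^1\Theta(\partial_q\Gamma,\partial_s\Gamma,\partial_t\Gamma)\,dq,
\qquad N=G_Y\circ K-G_X-\theta .$$
The function $\theta$ is continuous on all of $M\times M$. Both $\theta$ and the *null kernel* $N$ are symmetric, by property 3 of Lemma 1.

The term $\theta$ accounts for the homology of $M$. Call a finite invariant measure $\nu$ *null-homologous* if $\int b(X)\,d\nu=0$ for every smooth closed 1-form $b$. For an exact flow, $\mu$ is null-homologous.

**Lemma 2.** *An invariant measure $\nu$ is null-homologous for $X$ if and only if $k_*\nu$ is null-homologous for $Y$. If $\nu_1$ and $\nu_2$ are null-homologous, then $\iint\theta\,d\nu_1\,d\nu_2=0$.*

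*Proof.* Put $V_q(x)=\frac{d}{ds}\big|_{0}c_q(x_s)$, so that $V_0=X$ and $V_1=Y\circ k$. For a closed 1-form $b$, let $w_q(x)$ be its integral along the geodesic from $x$ to $c_q(x)$. Stokes' theorem gives
$$\int_0^1\big(b(V_q)-b(X)\big)(x_s)\,ds=w_q(x_1)-w_q(x).$$
Integrating against $\nu$ gives
$$\int b(V_q)\,d\nu=\int b(X)\,d\nu\qquad(q\in I).\tag{3}$$
Taking $q=1$ proves the first claim.

We have $\partial_s\Gamma=(V_q(x),0)$ and $\partial_t\Gamma=(0,V_q(y))$. A term $p_1^*a\wedge p_2^*b$ of bidegree $(3,0)$ or $(0,3)$ therefore contributes nothing to $\theta$. A term of bidegree $(2,1)$ contributes
$$\int_0^1 a(\partial_qc_q,V_q)(x)\;b(V_q)(y)\,dq,$$
whose integral in $y$ vanishes by (3). For bidegree $(1,2)$, the integral in $x$ vanishes in the same way. ∎

**Lemma 3.** *There are continuous functions $\eta_1,\eta_2$ on $\mathcal C$ with the following property. If $x,y$ lie on different orbits and $P\subset\mathbb R^2$ is a rectangle, then*
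$$\int_P N(x_s,y_t)\,ds\,dt=\int_{\partial P}\eta_1(x_s,y_t)\,ds+\eta_2(x_s,y_t)\,dt.$$

*Proof.* Consider continuous maps $Q\times\mathcal C\to M\times M$, where $Q$ is a cube of parameters. Call such a map *regular* if its first derivatives in the parameters and along $\Phi$ exist and are continuous on $Q\times\mathcal C$. Smooth maps are regular, and so is $K$. Interpolation by minimal geodesics between two nearby regular maps is regular.

The homotopy $k_q\times k_q$ takes $\mathcal C$ into itself. Approximate it by a smooth map $I\times\mathcal C\to\mathcal C$. At each point, make the error less than $\delta_0$ and less than half the distance from the image point to $\Delta$. Join the two ends of this approximation to the identity and to $K$ by minimal geodesics. These geodesics avoid $\Delta$.

Concatenate the three homotopies, using reparametrizations that are stationary at the junctions. This gives a regular homotopy
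$$F:I\times\mathcal C\to\mathcal C,\qquad F_0=\mathrm{id},\quad F_1=K,$$
which moves points by less than $3\delta_0$.

Let $q'\mapsto B(q',q,p)$ be the minimal geodesic in $M\times M$ from $\Gamma_q(p)$ to $F_q(p)$. Then $B$ is regular, and it is independent of $q'$ when $q\in\{0,1\}$.

If $x,y$ lie on different orbits, the map $(s,t)\mapsto(x_s,y_t)$ takes values in $\mathcal C$. Compose all the maps above with it. The compositions are $C^1$, so Stokes' theorem gives
$$\int_{I\times P}F^*\Theta=\int_P(K^*\Omega-\Omega)-\int_{I\times\partial P}F^*\Omega,$$
$$0=\int_{I\times P}F^*\Theta-\int_{I\times P}\Gamma^*\Theta+\int_{I\times I\times\partial P}B^*\Theta.$$
Subtracting, we obtain
$$\int_PN\,ds\,dt=\int_{I\times\partial P}F^*\Omega-\int_{I\times I\times\partial P}B^*\Theta.$$
So we may take
$$\eta_1=\int_I\Omega(\partial_qF,\partial_sF)\,dq-\int_{I^2}\Theta(\partial_{q'}B,\partial_qB,\partial_sB)\,dq'\,dq,$$
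and define $\eta_2$ in the same way with $\partial_t$ in place of $\partial_s$. ∎

If the $\eta_i$ were integrable, translation invariance would force $N$ to have mean zero. But a homeomorphism can twist arbitrarily fast at small scales, so we have no bound on $\eta_i$ near $\Delta$. The next section removes the need for one.

## 4. A vanishing theorem

**Lemma 4.** *Let $T_1,T_2$ be commuting invertible measure-preserving maps of a finite measure space $(W,\lambda)$. For $m\in\mathbb Z^2$ write $T^m=T_1^{m_1}T_2^{m_2}$. Let $u_1,u_2$ be measurable real functions such that*
$$g=(u_1\circ T_1-u_1)+(u_2\circ T_2-u_2)\in L^1(\lambda).$$
*For $p\in W$, form a graph on $\mathbb Z^2$ by joining $m$ to $m-e_i$ whenever $u_i(T^mp)\ne0$. Suppose that, for almost every $p$, every component of this graph meets every column $\{j\}\times\mathbb Z$ in a finite set. Then $\int g\,d\lambda=0$.*

*Proof.* Let $S_j(p)$ be the intersection of column $j$ with the component of the origin. Define
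$$a(p)=\sum_{m\in S_0(p)}u_1(T^mp),\qquad b(p)=\sum_{m\in S_0(p)}u_1(T^{m+e_1}p).$$
The nonzero terms of $a$ correspond exactly to the edges between $S_{-1}$ and $S_0$. Those of $b$ correspond to the edges between $S_0$ and $S_1$. Hence
$$b(T^mp)=a(p)\qquad\text{for }m\in S_{-1}(p).\tag{4}$$
Also, $a=0$ if $S_{-1}$ is empty, and $b=0$ if $S_1$ is empty.

Sum $g(T^mp)$ over $m\in S_0(p)$. Each nonzero $u_2$-term corresponds to an edge with both ends in $S_0$, so it appears twice with opposite signs. Therefore
$$\sum_{m\in S_0(p)}g(T^mp)=b(p)-a(p).\tag{5}$$

Invariance of $\lambda$ gives the mass transport identity
$$\int\sum_mJ(p,m)\,d\lambda=\int\sum_mJ(T^mp,-m)\,d\lambda,\tag{6}$$
valid when $J\ge0$ or $\int\sum_m|J|\,d\lambda<\infty$.

First take $J(p,m)=g(T^mp)\,\mathbf 1_{m\in S_0(p)}/|S_0(p)|$. Then $\sum_mJ(T^mp,-m)=g(p)$. The same computation with $|g|$ shows that $J$ is absolutely integrable. By (5) and (6), the function $(b-a)/|S_0|$ is integrable and
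$$\int g\,d\lambda=\int\frac{b-a}{|S_0|}\,d\lambda.\tag{7}$$

Next let $\tau_L(z)=\max(-L,\min(z,L))$, and take
$$J(p,m)=\frac{\tau_L(b(p))}{|S_0(p)|\,|S_1(p)|}\quad\text{for }m\in S_1(p),$$
with $J=0$ otherwise. Here $\sum_m|J|\le L$. The condition $-m\in S_1(T^mp)$ is equivalent to $m\in S_{-1}(p)$. When it holds, (4) gives
$$J(T^mp,-m)=\frac{\tau_L(a(p))}{|S_{-1}(p)|\,|S_0(p)|}.$$
So (6) becomes
$$\int\frac{\tau_L(b)-\tau_L(a)}{|S_0|}\,d\lambda=0 .$$
The integrand is dominated by $|b-a|/|S_0|$. Let $L\to\infty$ and use (7). ∎

For $\zeta>0$, define the open set
$$E_\zeta(x,y)=\{(s,t)\in\mathbb R^2:\ d(x_s,y_t)<\zeta\}.$$
Call $(x,y)$ *$\zeta$-thin* if every connected component of $E_\zeta(x,y)$ meets every vertical line $\{s\}\times\mathbb R$ in a bounded set.

**Proposition 5.** *Let $\lambda$ be a finite $\Phi$-invariant Borel measure on $M\times M$, and let $\zeta>0$. Suppose that $\lambda$-almost every pair lies on different orbits and is $\zeta$-thin. If $N\in L^1(\lambda)$, then $\int N\,d\lambda=0$.*

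*Proof.* Work on the invariant Borel set of pairs lying on different orbits. Choose $h>0$ with $h\max|X|\le\zeta/4$. Put $T_1=\Phi^{h,0}$ and $T_2=\Phi^{0,h}$, and define
$$v_1(x,y)=\int_0^h\eta_2(x,y_t)\,dt,\qquad v_2(x,y)=-\int_0^h\eta_1(x_s,y)\,ds.$$
By Lemma 3,
$$\sum_{i=1}^2(v_i\circ T_i-v_i)=\int_{[0,h]^2}N\circ\Phi^{s,t}\,ds\,dt.$$
The right side is integrable, with integral $h^2\int N\,d\lambda$.

Let $u_i=v_i\,\mathbf 1_{\{d(x,y)<\zeta/2\}}$. The functions $v_i-u_i$ are bounded, because they involve $\eta_1,\eta_2$ only on the compact set $\{d\ge\zeta/4\}$. Their coboundaries therefore have integral zero. Hence $g=\sum_i(u_i\circ T_i-u_i)$ is integrable, and $\int g\,d\lambda=h^2\int N\,d\lambda$.

If $u_i(T^m(x,y))\ne0$, then the segment from $hm$ to $h(m-e_i)$ lies in $E_\zeta(x,y)$. So each component of the graph of Lemma 4 is either a single vertex or, after scaling by $h$, lies in one component of $E_\zeta(x,y)$. By thinness it meets each column in a finite set. Lemma 4 gives $\int g\,d\lambda=0$. ∎

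## 5. Loop-free points and thin pairs

**Lemma 6.** *A point $p$ is loop-free in each of the following cases.*

1. *Near $p$ we have $X=\rho W$, with $\rho\ge0$ and $W$ continuous and nowhere zero. This includes the case $X(p)\ne0$.*
2. *$p$ is a fixed point with a compact neighbourhood $U$ that contains no other complete orbit.*
3. *$X$ is smooth and divergence-free, $X(p)=0$, and $DX(p)$ has an eigenvalue off the imaginary axis. This includes all nondegenerate zeros.*

*Proof.* (1) Choose a smooth function $w$ with $dw(W)\ge|W|$ near $p$. Then $dw(X)\ge|X|$ there. So the length of an orbit arc near $p$ is at most the difference of the values of $w$ at its endpoints.

(2) Suppose not. After passing to a subsequence, there are orbit arcs $\gamma_j:[0,\ell_j]\to U$ whose two endpoints converge to one point $z$, and times $t_j$ with $\gamma_j(t_j)\to z'\ne z$.

If $\ell_j$ has a bounded subsequence, then $z$ and $z'$ lie on a nonconstant periodic orbit in $U$, which is impossible. So $\ell_j\to\infty$. The initial parts of the arcs show that the forward orbit of $z$ lies in $U$, and the final parts show the same for its backward orbit. Hence $z=p$.

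Since $p$ is fixed and $z'\ne p$, both $t_j$ and $\ell_j-t_j$ tend to infinity. So the whole orbit of $z'$ lies in $U$, a contradiction.

(3) The matrix $DX(p)$ is real and has trace zero. So either $p$ is hyperbolic, or the spectrum is $\{\beta,0,-\beta\}$ with $\beta>0$.

In the first case, (2) applies by the Hartman–Grobman theorem. In the second, the reduction principle [Sh] says that the flow is locally topologically equivalent to
$$\dot u=u,\qquad\dot v=-v,\qquad\dot z=c(z),$$
where the last equation is the flow on a centre manifold. Each coordinate is monotone along orbits, so an arc lies in the coordinate box spanned by its endpoints. Hence $p$ is loop-free.

Finally, a real $3\times3$ matrix has a real eigenvalue. At a nondegenerate zero this eigenvalue is nonzero, so it lies off the imaginary axis. ∎

**Lemma 7.** *Let $S$ be a compact invariant set of loop-free points. For every sufficiently small $\varepsilon>0$ there is $\zeta>0$ with the following property. If $y\in S$ and no half-orbit of $y$ lies in a ball of radius $\varepsilon$, then $(x,y)$ is $\zeta$-thin for every $x\in M$.*

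Here a half-orbit is a set $\{y_t:t\ge t_0\}$ or $\{y_t:t\le t_0\}$.

*Proof.* Cover $S$ by finitely many open sets as in the definition of loop-free. Take $\varepsilon$ so small that every subset of $S$ of diameter at most $2\varepsilon$ lies in one of them. Then there is $\zeta\in(0,\varepsilon/2)$ such that no orbit arc in $S$ has both endpoints within $2\zeta$ of each other and diameter in $[\varepsilon/2,2\varepsilon]$.

Write $E=E_\zeta(x,y)$. For $t\le t'$ put
$$D(s;t,t')=\max_{t\le u\le t'}d(x_s,y_u).$$
By the choice of $\zeta$,
$$(s,t),(s,t')\in E\quad\Longrightarrow\quad D(s;t,t')\ne\varepsilon.\tag{8}$$

Call two points $(s,t),(s,t')\in E$ *equivalent* if $D(s;t,t')<\varepsilon$. This says that $t$ and $t'$ lie in the same component of $\{u:d(x_s,y_u)<\varepsilon\}$. It is therefore an equivalence relation on each vertical slice of $E$. Its classes are bounded, by the hypothesis on $y$. It has two further properties.

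- Points joined by a vertical segment in $E$ are equivalent, since $\zeta<\varepsilon$.
- Suppose $[s,s']\times\{t\}$ and $[s,s']\times\{t'\}$ both lie in $E$. Then their left endpoints are equivalent if and only if their right endpoints are. This follows from (8) and the continuity of $D$ in $s$.

Now take two points on the same vertical line and in the same component of $E$. Since $E$ is open, they are joined in $E$ by a finite chain of horizontal and vertical segments. Let $s_0<\dots<s_l$ be the first coordinates of the endpoints of these segments.

Form a graph whose vertices are the equivalence classes on the lines $s=s_i$. Join two classes on consecutive lines when a horizontal segment in $E$ connects them. By the second property, each vertex has at most one neighbour on its left and at most one on its right. So each component of the graph has at most one vertex on each line.

By the first property, our chain stays in one component of this graph. The two given points are therefore equivalent. Hence each component of $E$ meets each vertical line in a subset of one bounded class. ∎

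## 6. Proofs of the theorems

Every orbit has zero volume. So, for any finite measure $\nu$, almost every pair for $\nu\times\mu$ or $\mu\times\nu$ lies on different orbits.

### Proof of Theorem A

Make the reduction of §3, so that $k_*\mu=\mu'$. Define the null Hamiltonian
$$n(x)=\int_MN(x,y)\,d\mu(y).$$
By §2, applied to both $\mu$ and $\mu'$, the function $n$ is continuous, and $N\in L^1(\nu\times\mu)$ for every finite measure $\nu$. By (2) and Lemma 2,
$$\int n\,d\mu=\mathcal H(Y)-\mathcal H(X).\tag{9}$$

Let $\nu$ be an ergodic invariant probability measure with support $S$. For $\nu$-almost every point, every half-orbit is dense in $S$. We show that $\int n\,d\nu=0$ in each of three cases.

*Case (a): the set $\{y:\kappa(y)=S\}$ has zero volume.* Consider the invariant Borel sets
$$U_j=\Big\{y:\ \limsup_{t\to+\infty}d(y_t,S)>\tfrac1j\ \text{ and }\ \limsup_{t\to-\infty}d(y_t,S)>\tfrac1j\Big\},$$
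$$U_j'=\Big\{y\in S:\ \max_{z\in S}d(z,\kappa(y))>\tfrac1j\Big\}.$$
By Poincaré recurrence, the sets $U_j$ increase to $M\setminus S$ up to a $\mu$-null set. By hypothesis, the sets $U'_j$ increase to $S$ up to a $\mu$-null set.

If $x\in S$ and $y\in U_j$, then $E_{1/j}(x,y)$ misses horizontal lines at arbitrarily large positive and negative heights. So $(x,y)$ is $1/j$-thin. For the same reason, $(y,x)$ is $1/j$-thin if $y\in U_j'$ and every half-orbit of $x$ is dense in $S$.

Apply Proposition 5 to $\nu\times\mu|_{U_j}$ and to $\mu|_{U_j'}\times\nu$. Since $N$ is symmetric, its integral over $M\times(U_j\cup U_j')$ against $\nu\times\mu$ is zero. Letting $j\to\infty$ gives $\int n\,d\nu=0$.

This case includes every measure carried by a fixed point or a periodic orbit.

*Case (b): every zero of $X$ in $S$ is loop-free.* By case (a) we may assume that $S$ is not a point. By Lemma 6, every point of $S$ is loop-free. Apply Lemma 7 with $2\varepsilon<\operatorname{diam}S$. It shows that $(\mu\times\nu)$-almost every pair is $\zeta$-thin. Proposition 5 and the symmetry of $N$ give $\int n\,d\nu=0$.

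*Case (c): $X$ is smooth and $\nu$ has a nonzero Lyapunov exponent.* Again we may assume that $S$ is not a point. The flow direction has exponent zero, and the three exponents sum to zero. So both transverse exponents are nonzero, that is, $\nu$ is hyperbolic.

We use the theorem of Li, Liang and Liu [LLL], which extends Katok's closing theorem to flows with zeros. It says that, for a smooth vector field on a closed manifold, every ergodic hyperbolic measure not carried by a zero is a weak-$*$ limit of invariant probability measures on periodic orbits. These measures annihilate $n$ by case (a). Since $n$ is continuous, so does $\nu$.

To conclude, write the ergodic decomposition as $\mu=\int\nu_x\,d\mu(x)$. For almost every $x$, the support of $\nu_x$ is $\kappa(x)$. In the smooth case, the exponents of $\nu_x$ are those of $x$. By hypothesis, almost every $\nu_x$ therefore falls under one of the three cases. So $\int n\,d\mu=0$, and (9) proves the theorem. ∎

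### Proof of the Corollary

In cases 1 and 2, condition (b) holds everywhere by Lemma 6. In case 3, each orbit closure lies in a level set, so (a) holds everywhere. Case 4 is condition (c). ∎

### Proof of Theorem B

Orient $M$ by $\alpha\wedge d\alpha$, and orient $M'$ so that $f$ preserves orientation. Then $\mu'=\sigma\,\alpha'\wedge d\alpha'$ for some $\sigma\in\{1,-1\}$, and
$$\iota_R\mu=d\alpha,\qquad\iota_{R'}\mu'=d(\sigma\alpha').$$
Make the reduction of §3 with $X=R$ and $Y=rR'$.

The time-changed flow preserves $\mu'/r$. This measure is null-homologous for $Y$, because $\int b(Y)\,d\mu'/r=\int b(R')\,d\mu'=0$ for closed $b$. Put $\nu=k^{-1}_*(\mu'/r)$, which is invariant under the flow of $R$. By Lemma 2, both $\nu$ and $\mu$ are null-homologous for $R$, and $k_*\mu$ is null-homologous for $Y$.

The kernel $G_R$ is integrable against $\nu\times\mu$, because the second factor has bounded density. The kernel $G_Y$ is integrable against $K_*(\nu\times\mu)=(\mu'/r)\times k_*\mu$, because the first factor has bounded density. So $N\in L^1(\nu\times\mu)$.

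Since $R$ has no zeros, every point is loop-free, and for small $\varepsilon$ no half-orbit lies in a ball of radius $\varepsilon$. By Lemma 7 with $S=M$, there is $\zeta>0$ for which every pair is $\zeta$-thin. Proposition 5 and Lemma 2 now give
$$\iint G_Y\;d(\mu'/r)\,d(k_*\mu)=\iint G_R\;d\nu\,d\mu.\tag{10}$$

Let $A$ and $A'$ be the primitives given by Lemma 1 for $(R,\mu)$ and $(R',\mu')$. The forms $A-\alpha$ and $A'-\sigma\alpha'$ are closed. By (1), and because $\nu$ is null-homologous, the right side of (10) is
$$\int A(R)\,d\nu=\int\alpha(R)\,d\nu=\int\frac{d\mu'}r .$$
We have $G_Y(x,y)=r(x)r(y)G_{R'}(x,y)$. By symmetry and (1), and because $k_*\mu$ is null-homologous, the left side of (10) is
$$\int A'(Y)\,d(k_*\mu)=\sigma\int\alpha'(Y)\,d(k_*\mu)=\sigma\int r\circ k\,d\mu .$$
Both $\int d\mu'/r$ and $\int r\circ k\,d\mu$ are positive. So $\sigma=1$, and the stated identity follows.

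Finally, if $r\ge1$ then
$$\mu(M)\le\int r\circ f\,d\mu=\int\frac{d\mu'}{r}\le\mu'(M'),$$
and equality forces $r\equiv1$. ∎
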